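\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\let\leq\leqslant
\let\geq\geqslant

\title{The longest monotone path in an edge-ordered graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a polylogarithmic factor, how long a monotone path must appear in an edge-ordered graph of given average degree. Namely, every edge-ordered graph of average degree $d$ has a monotone path of length $\Omega(d/\log^3 d)$, whereas the edges of $K_n$ can be ordered so that all monotone paths have length $O(n/\log n)$. Thus the answer to a 1971 question of Chv\'atal and Koml\'os on complete graphs is $n/(\log n)^{\Theta(1)}$, and in particular it is not linear. The lower bound improves results of R\"odl and of Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran and Wagner, and the upper bound improves the bound $(1/2+o(1))n$ of Calderbank, Chung and Sturtevant. We find the path by a weighted exploration resembling one that Christoph, Morawski and Wigderson used to study percolation.
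\end{abstract}

\section{Introduction}
An \emph{edge-ordered graph} is a finite simple graph together with a total order on its edges. A path in such a graph is \emph{monotone} if its edges appear in increasing order when it is traversed in one of its two directions. The \emph{altitude} $f(G)$ of a graph $G$ is the largest $k$ such that every ordering of $E(G)$ has a monotone path with $k$ edges. In 1971, in a study of generalizations of the Erd\H{o}s--Szekeres theorem on monotone subsequences, Chv\'atal and Koml\'os \cite{CK} asked for the altitude of the complete graph $K_n$.

They also posed the question for trails, which may revisit vertices, and this version was soon solved by Graham and Kleitman \cite{GK}. In fact, every edge-ordered graph of average degree $d$ has a monotone trail of length at least $d$. A well-known proof, attributed to Friedgut, places a pedestrian at each vertex and calls out the edges in order, each time swapping the two pedestrians at its ends. The average pedestrian then takes $d$ steps. Nothing in this argument stops a pedestrian from returning to the same few vertices, and the problem for paths has proved much harder.

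Graham and Kleitman showed that $(1-o(1))\sqrt n\leq f(K_n)\leq 3n/4$, and R\"odl \cite{Rodl} extended the lower bound by proving $f(G)\geq(1-o(1))\sqrt d$ for all graphs of average degree $d$. The exponent $1/2$ was not improved, even for complete graphs, until Milans \cite{Milans} obtained $f(K_n)=\Omega((n/\log n)^{2/3})$ more than forty years later. To our knowledge, the best bounds to date are the following ones. The first is due to Buci\'c, Kwan, Pokrovskiy, Sudakov, Tran and Wagner \cite{BKPSTW}, and the second was proved by Calderbank, Chung and Sturtevant \cite{CCS} in 1984.

\begin{theorem}[\cite{BKPSTW,CCS}]\label{thm:known}
Every $n$-vertex graph $G$ of average degree $d\geq 2$ satisfies
\[
f(G)\geq d/2^{O(\sqrt{\log d\log\log n})}.
\]
On the other hand, $f(K_n)\leq (1/2+o(1))n$.
\end{theorem}

Two basic questions remain after Theorem~\ref{thm:known}. The first is whether $f(K_n)$ is linear in $n$. Random orderings suggest that it might be: following work of Lavrov and Loh \cite{LL}, Martinsson \cite{Martinsson} proved that almost all orderings of $K_n$ have a monotone Hamilton path. The second is whether there is a nearly linear lower bound in terms of $d$ alone. When $n$ is very large compared to $d$, Theorem~\ref{thm:known} gives nothing, and one is left with R\"odl's square root.

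\subsection{Main results: the altitude up to logarithmic factors}
We answer both questions, beginning with the second.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that every graph $G$ of average degree $d\geq2$ satisfies
\[
f(G)\geq \frac{c\,d}{\log^3 d}.
\]
\end{theorem}

\noindent The theorem makes no assumption on the order or the maximum degree of $G$, and it improves on Theorem~\ref{thm:known} for complete graphs as well.

One might hope that a more careful argument would remove the logarithms altogether. Our second result shows that this is impossible. Here and below, $\log$ has base $2$.

\begin{theorem}\label{thm:upper}
As $n\to\infty$, we have
\[
f(K_n)\leq (16+o(1))\frac{n}{\log n}.
\]
\end{theorem}

Together, the two theorems give
\[
f(K_n)=\frac{n}{(\log n)^{\Theta(1)}},
\]
and likewise the least altitude of a graph of average degree at least $d$ is $d/(\log d)^{\Theta(1)}$. We do not determine the exponent of the logarithm, which our results place between $1$ and $3$.

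After fixing notation and sketching both proofs, we construct in Section~\ref{sec:prelim} the vector that guides our search for a path. Section~\ref{sec:explore} studies how this vector reacts to the removal of a vertex. Theorems~\ref{thm:lower} and~\ref{thm:upper} are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusion} lists some open questions.

\subsection{Notation}
The length of a path is its number of edges. We write $N(v)$ and $d_G(v)$ for the neighbourhood and the degree of a vertex $v$, and $\ln$ for the natural logarithm. For a positive integer $k$, let $\nu(k)$ be the largest $i$ such that $2^i$ divides $k$, and let $k^-=k-2^{\nu(k)}$. Thus $k^-$ arises from $k$ by changing the lowest $1$ in its binary expansion to a $0$. For a binary string $\sigma$, we write $|\sigma|$ for its length, $\sigma|i$ for its prefix of length $i$, and $\sigma c$ for the string obtained by appending the bit $c$. The symbol $\oplus$ denotes coordinatewise addition modulo $2$.

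\subsection{Proof outline}
Our use of vertex weights for Theorem~\ref{thm:lower} is inspired by the work of Christoph, Morawski and Wigderson \cite{CMW} on percolation. To find a large component in a random subgraph of an irregular graph, they let the Perron eigenvector guide an exploration, starting from its largest entry and measuring progress by weight instead of size. Three facts drive their argument. The eigenvalue is at least the average degree. The eigenvalue equation forces the explored set to expand in weight \cite[Lemma~2.2]{CMW}. Finally, under a degree condition, removing a light set changes the eigenvalue very little \cite[Lemma~2.3]{CMW}, so one can recompute the vector and carry on.

The eigenvector does not see the order of the edges, and we use a different vector with three analogous properties. Give each vertex $v$ a water tank whose base area $w(v)$ is roughly $1+d_G(v)/d$. Go through the edges in order, and at each edge pour one unit of water into the lower of the two tanks at its ends. This resembles the power iteration. Like multiplication by a nonnegative matrix, written in logarithmic coordinates, pouring is order-preserving and commutes with adding a constant. The resulting levels are closely related to the height tables introduced by Milans \cite{Milans} and used in \cite{BKPSTW}. Those papers also proceed by removing vertices and bounding the drop in height.

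The first two properties are now easy. Counting the water shows that some level reaches $\Omega(d)$. Moreover, a vertex $v$ can only reach level $H$ if at least $w(v)$ of its neighbours had level at least $H-2$ when their edges to $v$ were processed. We would like to move to one of these neighbours, remove $v$, recompute all levels, and repeat, thereby tracing a monotone path backwards.

The difficulty lies in the third property. Removing $v$ directly deprives each neighbour of at most one unit of water, but pouring moves these deficits around. A single deficit could be handed from one neighbour of $v$ to the next, growing each time. To prevent this, we give each vertex $L\approx\log d$ additional tanks, the $j$th of which is mixed with the main tank at intervals of about $2^jw(v)$ edges. We then track the sum of $e^{\theta\delta}$ over all tanks, weighted by area, where $\delta$ is the deficit. This exponential of ``weight due minus weight received'' is a deterministic counterpart of the supermartingale in \cite[Lemma~2.5]{CMW}; similar potentials are standard in load balancing \cite{PTW}. Pouring never increases the sum. Each missing edge multiplies one term by at most $e^\theta$, while bringing a large deficit to a new neighbour of $v$ wastes an $\Omega(1/L)$ fraction of that term in mixing. If $\theta$ is a small multiple of $1/L$, the waste dominates. It follows that each step of the path costs only $O(\log^2d)$, out of an initial level of $\Omega(d/\log d)$.

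The proof of Theorem~\ref{thm:upper} is independent of all this. Halve both sides of a complete bipartite graph, list two disjoint blocks of the resulting four before the other two, and recurse. A monotone path visits at most one block from each pair, and two such blocks always share a side. The construction in \cite{CCS} also orders edges by binary sums of vertex labels. The new feature here is that every branch of the recursion uses its own random halving. The chosen blocks that contain a given vertex then form a critical branching process, which is likely to die out. As a result, the edges of any monotone path can be covered by few vertices.

\section{Preliminaries}\label{sec:prelim}
Throughout Sections~\ref{sec:prelim} and~\ref{sec:explore}, we fix an $n$-vertex graph $G$ of average degree $d\geq2$, with vertex set $V$ and edges $e_1<e_2<\dots<e_m$. We set
\[
L=\lceil\log d\rceil\qquad\text{and}\qquad w(v)=\lfloor d_G(v)/d\rfloor+1\quad\text{for }v\in V.
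\]
The weights $w(v)$ are positive integers, and they satisfy
\begin{equation}\label{eq:weights}
d_G(v)<d\,w(v)\qquad\text{and}\qquad \sum_{v\in V}w(v)\leq 2n.
\end{equation}
We first describe the two operations on tanks, and then use them to define the levels.

\subsection{Inequalities for pouring and mixing}
Consider two tanks with base areas $\alpha,\beta>0$ and levels $x,y\in\mathbb R$, and put $z=(\alpha x+\beta y+1)/(\alpha+\beta)$. \emph{Pouring} replaces $(x,y)$ by
\[
(x',y')=\begin{cases}
(x+1/\alpha,\;y)&\text{if }x+1/\alpha\leq y,\\
(x,\;y+1/\beta)&\text{if }y+1/\beta\leq x,\\
(z,z)&\text{otherwise.}
\end{cases}
\]
The second part of the next lemma says that pouring can only even out the difference between two configurations. It is an instance of a general principle for order-preserving maps that conserve mass, going back to Crandall and Tartar \cite{CT}.

\begin{lemma}[Pouring]\label{lem:pour}
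The following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\alpha x'+\beta y'=\alpha x+\beta y+1$, as well as $0\leq x'-x\leq1/\alpha$ and $0\leq y'-y\leq 1/\beta$. If $x'>x$, then $y'\geq x'$.
\item Suppose that pouring, with the same areas, takes $(\tilde x,\tilde y)$ to $(\tilde x',\tilde y')$. Then both $x'-\tilde x'$ and $y'-\tilde y'$ lie in the closed interval with endpoints $x-\tilde x$ and $y-\tilde y$. Moreover, every convex function $\phi:\mathbb R\to\mathbb R$ satisfies
\[
\alpha\phi(x'-\tilde x')+\beta\phi(y'-\tilde y')\leq\alpha\phi(x-\tilde x)+\beta\phi(y-\tilde y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A direct calculation shows that $z\leq x$ if and only if $y+1/\beta\leq x$, and that $z\geq x+1/\alpha$ if and only if $x+1/\alpha\leq y$. Hence $x'$ is the median of $x$, $z$ and $x+1/\alpha$. By symmetry, $y'$ is the median of $y$, $z$ and $y+1/\beta$. This gives the bounds on $x'-x$ and $y'-y$, and the rest of (a) is read off from the three cases.

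The median formulas also show that $x'$ and $y'$ are nondecreasing in both $x$ and $y$, and that adding a constant to both $x$ and $y$ adds it to both $x'$ and $y'$. Let $[a,b]$ be the interval in (b). Coordinatewise, we have
\[
(\tilde x+a,\tilde y+a)\leq(x,y)\leq(\tilde x+b,\tilde y+b),
\]
and pouring preserves these inequalities. This proves the first claim in (b). Now let $\ell$ be an affine function that agrees with $\phi$ at $a$ and $b$, so that $\phi\leq\ell$ on $[a,b]$. By (a),
\[
\alpha\phi(x'-\tilde x')+\beta\phi(y'-\tilde y')\leq\alpha\ell(x'-\tilde x')+\beta\ell(y'-\tilde y')=\alpha\ell(x-\tilde x)+\beta\ell(y-\tilde y).
\]
In the last expression $\ell$ is evaluated only at $a$ and $b$, so it may be replaced by $\phi$.
\end{proof}

Our second operation is \emph{mixing}, which replaces the levels of several tanks of equal area by their mean. Here we need a quantitative form of convexity.

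\begin{lemma}[Mixing]\label{lem:mix}
Let $\theta>0$, and let $\delta_0,\dots,\delta_r$ be real numbers with mean $\bar\delta$. Then
\[
\sum_{j=0}^re^{\theta\delta_j}-(r+1)e^{\theta\bar\delta}\geq\bigl(e^{\theta\bar\delta/2}-e^{\theta\delta_r/2}\bigr)^2.
\]
\end{lemma}
\begin{proof}
Write $y_j=e^{\theta\delta_j/2}$ and $y=e^{\theta\bar\delta/2}$. As $y$ is the geometric mean of the $y_j$, we have $\sum_jy_j\geq(r+1)y$. Therefore
\[
(y-y_r)^2\leq\sum_j(y-y_j)^2=\sum_jy_j^2-2y\sum_jy_j+(r+1)y^2\leq\sum_jy_j^2-(r+1)y^2.\qedhere
\]
\end{proof}

\subsection{The levels as a guiding vector}
In the following definition, $S$ should be thought of as the set of vertices that the path has already left.

\begin{definition}[Levels]\label{def:levels}
Let $S\subseteq V$. Each vertex $v$ has $L+1$ tanks, numbered $0,1,\dots,L$, all with base area $w(v)$ and initial level $0$. For $t=1,\dots,m$, step $t$ consists of the following two operations, in this order.
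\begin{enumerate}
\item If $e_t$ has no endpoint in $S$, apply pouring to the two tanks numbered $0$ at its endpoints.
\item For each endpoint $v$ of $e_t$, check whether $e_t$ is the $(k\,w(v))$th smallest edge of $G$ at $v$ for some positive integer $k$. If so, mix the tanks $0,1,\dots,\nu(k)+1$ of $v$. We call this the \emph{$k$th mixing} at $v$.
\end{enumerate}
For $0\leq t\leq m$, let $h^S_t(v,j)$ be the level of tank $j$ at $v$ after $t$ steps, and let $H^S_t(v)=\max_jh^S_t(v,j)$.
\end{definition}

By \eqref{eq:weights}, every $k$ that occurs satisfies $k<d\leq2^L$. So $\nu(k)+1\leq L$, and the tanks to be mixed do exist. Note that the schedule of mixings does not depend on $S$.

The next two lemmas are analogues of the bound on the eigenvalue and of the eigenvalue equation.

\begin{lemma}[Some level is high]\label{lem:high}
There is a vertex $v$ with $H^\emptyset_m(v)\geq d/(8L)$.
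\end{lemma}
\begin{proof}
Each pouring adds one unit of volume, and mixing preserves volume. Hence
\[
\sum_{v\in V}w(v)\sum_{j=0}^Lh^\emptyset_m(v,j)=m=dn/2.
\]
By \eqref{eq:weights}, the total base area is at most $2n(L+1)\leq4nL$, and the lemma follows by averaging.
\end{proof}

\begin{lemma}[High vertices expand according to their weight]\label{lem:expand}
Let $S\subseteq V$, let $v\notin S$, and suppose that $H=H^S_t(v)\geq1$. Then there are at least $w(v)$ indices $s\leq t$ such that $e_s=uv$ for a vertex $u\notin S$ with
\[
h^S_{s-1}(u,0)\geq H-2.
\]
\end{lemma}
\begin{proof}
Consider $M_s=\max\{H^S_s(v),H-1\}$, so that $M_0=H-1$ and $M_t=H$. Mixing cannot raise the highest level at $v$, and pouring raises it by at most $1/w(v)$. So there are at least $w(v)$ indices $s\leq t$ with $M_s>M_{s-1}$.

At such a step, a pouring must have raised tank $0$ of $v$ to a level above $H-1$. In particular, $e_s=uv$ for some $u\notin S$. By Lemma~\ref{lem:pour}(a), tank $0$ of $u$ was also above $H-1$ right after this pouring, and it had risen by at most $1/w(u)\leq1$.
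\end{proof}

\section{Exploring a monotone path}\label{sec:explore}
We now show that removing a vertex $v$ has little effect on the levels of its neighbours, measured at the moments when their edges to $v$ are processed. This is the main step of the proof.

\begin{lemma}[Removing a vertex barely lowers its neighbours]\label{lem:remove}
Let $\theta=1/(12L)$, let $S\subseteq V$ and let $v\notin S$. For $u\in N(v)$, let $s(u)$ be the index with $e_{s(u)}=uv$. Then
\[
\sum_{u\in N(v)}\exp\Bigl(\theta\bigl(h^S_{s(u)-1}(u,0)-h^{S\cup\{v\}}_{s(u)-1}(u,0)\bigr)\Bigr)\leq6\,d_G(v).
\]
\end{lemma}
\begin{proof}
Let $X_u$ be the term corresponding to $u$, and let $X=\sum_{u\in N(v)}X_u$. Run the processes for $S$ and for $S\cup\{v\}$ side by side. At any moment, and for any $u\neq v$, let the \emph{deficit} $\delta(u,j)$ be the level of tank $j$ at $u$ in the first process minus its level in the second. We follow the potential
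\[
\Psi=\sum_{u\neq v}w(u)\sum_{j=0}^Le^{\theta\delta(u,j)}
\]
through the three kinds of operation that can change it.

\medskip\noindent\textbf{Pouring at an edge not containing $v$.} This happens in both processes or in neither. By Lemma~\ref{lem:pour}(b), nonnegative deficits stay nonnegative and $\Psi$ does not increase.

\medskip\noindent\textbf{Pouring at an edge $uv$.} This can only happen in the first process. It increases $\delta(u,0)$ by an amount in $[0,1/w(u)]$, and changes no other deficit. Since $e^y-1\leq2y$ for $y\in[0,1]$, the potential increases by at most
\[
w(u)X_u\bigl(e^{\theta/w(u)}-1\bigr)\leq2\theta X_u.
\]

\medskip\noindent\textbf{The $k$th mixing at a vertex $u\neq v$.} This happens in both processes, so it replaces the deficits of the tanks $0,\dots,\nu(k)+1$ at $u$ by their mean $\bar\delta$. Define $g_k(u)=e^{\theta\bar\delta/2}$, and put $g_0(u)=1$. Tank $\nu(k)+1$ is never poured into, and it takes part in exactly those mixings whose number is a multiple of $2^{\nu(k)}$. Thus it was last involved in mixing number $k^-$, or is still untouched if $k^-=0$. In both cases, its deficit $\delta$ just before the $k$th mixing satisfies $e^{\theta\delta/2}=g_{k^-}(u)$. By Lemma~\ref{lem:mix} and $w(u)\geq1$, the potential decreases by at least $(g_k(u)-g_{k^-}(u))^2$.

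\medskip
The deficits start at zero, and the three cases show that they remain nonnegative. So the final value of $\Psi$ is at least its initial value, and the total decrease is at most the total increase. Writing
\[
D_u=\sum_k\bigl(g_k(u)-g_{k^-}(u)\bigr)^2,
\]
where the sum is over all mixings at $u$, we conclude that
\begin{equation}\label{eq:budget}
\sum_{u\neq v}D_u\leq2\theta X.
\end{equation}

Next we bound $X_u$ in terms of $D_u$. Fix $u\in N(v)$, and let $k\geq0$ be the number of mixings at $u$ during the first $s(u)-1$ steps. Fewer than $w(u)$ edges at $u$ are processed after the last of these mixings (or after the start, if $k=0$) and before step $s(u)$. Each of them raises tank $0$ of $u$ by at most $1/w(u)$ in the first process, and does not lower it in the second. So $\delta(u,0)$ grows by at most $1$ in this period, and
\[
X_u\leq e^\theta g_k(u)^2.
\]
Since $k<2^L$, the sequence $k,k^-,(k^-)^-,\dots$ reaches $0$ within $L$ steps. Telescoping along it and applying the Cauchy--Schwarz inequality gives $(g_k(u)-1)^2\leq LD_u$. As $e^\theta\leq3/2$, it follows that
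\[
X_u\leq\frac32\Bigl(2+2\bigl(g_k(u)-1\bigr)^2\Bigr)\leq3+3LD_u.
\]
Finally, we sum over the edges at $v$. Because $G$ is simple, each $D_u$ is counted at most once. By \eqref{eq:budget},
\[
X\leq3d_G(v)+6L\theta X=3d_G(v)+X/2,
\]
and hence $X\leq6d_G(v)$.
\end{proof}

A vertex of large degree can do more damage when it is removed, but by Lemma~\ref{lem:expand} it also offers more ways to continue. The weights were chosen so that these two effects cancel, which is why neither $n$ nor the maximum degree appears in the next lemma.

\begin{lemma}[One step of the exploration]\label{lem:step}
Let $S\subseteq V$, let $v\notin S$, and suppose that $H^S_t(v)\geq1$. Then there are an index $s\leq t$ and a vertex $u\notin S\cup\{v\}$ such that $e_s=uv$ and
\[
H^{S\cup\{v\}}_{s-1}(u)\geq H^S_t(v)-32L^2.
\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem:expand} provides at least $w(v)$ edges $e_s=uv$ with $s\leq t$, $u\notin S$ and $h^S_{s-1}(u,0)\geq H^S_t(v)-2$. For one of them, the corresponding term in Lemma~\ref{lem:remove} is at most $6d_G(v)/w(v)$, which is less than $6d$ by \eqref{eq:weights}. For this edge,
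\[
H^{S\cup\{v\}}_{s-1}(u)\geq h^{S\cup\{v\}}_{s-1}(u,0)\geq H^S_t(v)-2-12L\ln(6d).
\]
Since $L\geq1$, we have $\ln(6d)\leq\ln6+L\ln2\leq5L/2$. The loss is therefore at most $2+30L^2\leq32L^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:lower}}
We start at a highest vertex and apply Lemma~\ref{lem:step} for as long as the level allows.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix any ordering of $E(G)$, adopt the notation of Section~\ref{sec:prelim}, and let $\ell=\lfloor d/(256L^3)\rfloor$. We construct distinct vertices $v_0,\dots,v_\ell$ and times $t_0>\dots>t_\ell\geq0$ such that, with $S_i=\{v_0,\dots,v_{i-1}\}$,
\begin{equation}\label{eq:invariant}
H^{S_i}_{t_i}(v_i)\geq\frac d{8L}-32L^2i.
\end{equation}
Take $t_0=m$, and let $v_0$ be given by Lemma~\ref{lem:high}. Suppose that $v_i$ and $t_i$ have been chosen for some $i<\ell$. The right-hand side of \eqref{eq:invariant} is then at least $32L^2\geq1$. So Lemma~\ref{lem:step} gives an edge $e_s=v_iv_{i+1}$ with $s\leq t_i$ and $v_{i+1}\notin S_{i+1}$, for which \eqref{eq:invariant} holds at $i+1$ with $t_{i+1}=s-1$.

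The index of the edge $v_iv_{i+1}$ lies in the interval $(t_{i+1},t_i]$. Hence $v_\ell v_{\ell-1}\dots v_0$ is a monotone path of length $\ell$. A single edge is also a monotone path, so
\[
f(G)\geq\max\{1,\ell\}\geq\frac d{512L^3}.
\]
The theorem follows because $L\leq2\log d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Let $n$ be large, let $V=V(K_n)$, and set
\[
r=\Bigl\lfloor\tfrac12\log n-2\log\log n\Bigr\rfloor.
\]
In this subsection, a \emph{string} is a binary string of length at most $2r$, and a \emph{leaf} is a string of length exactly $2r$. For each $v\in V$ and each string $\sigma$ that is not a leaf, including the empty string, choose a uniformly random bit $b_\sigma(v)$, with all choices independent.

\begin{definition}[The ordering]
The \emph{type} of an edge $uv$ is the leaf $\tau=\tau_1\dots\tau_{2r}$ defined recursively by
\[
\tau_{i+1}=b_{\tau|i}(u)\oplus b_{\tau|i}(v)\qquad\text{for }0\leq i<2r.
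\]
We order the edges of $K_n$ lexicographically by type, breaking ties arbitrarily.
\end{definition}

For a string $\sigma$ of length $i$, define the \emph{signature} of a vertex $v$ to be
\[
s_\sigma(v)=\bigl(b_{\sigma|0}(v),\dots,b_{\sigma|(i-1)}(v)\bigr).
\]
If the type of $uv$ begins with $\sigma$, then by definition
\begin{equation}\label{eq:signature}
s_\sigma(u)\oplus s_\sigma(v)=\sigma.
\end{equation}

We record the blocks that a path visits by a \emph{selection} $x$, which assigns a bit $x_\sigma$ to each nonempty string $\sigma$. Given $x$ and a string $\sigma$ of length $i$, put $a_\sigma=(x_{\sigma|1},\dots,x_{\sigma|i})$ and
\[
A_\sigma=\{v\in V:s_\sigma(v)=a_\sigma\},\qquad B_\sigma=\{v\in V:s_\sigma(v)=a_\sigma\oplus\sigma\}.
\]
These two sets coincide if $\sigma$ consists of zeros, and both equal $V$ if $\sigma$ is empty.

\begin{lemma}[Monotone paths follow a selection]\label{lem:selection}
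Fix any outcome of the random bits, and let $P$ be a monotone path. Then there is a selection $x$ such that, for every string $\sigma$, each edge of $P$ whose type begins with $\sigma$ has one endpoint in $A_\sigma$ and the other in $B_\sigma$.
\end{lemma}
\begin{proof}
We choose the bits of $x$ in order of increasing length. The claim is trivial for the empty string. Suppose that it holds for a string $\sigma$ that is not a leaf, and let $c\in\{0,1\}$. The edges of $K_n$ whose type begins with $\sigma c$ form an interval in the ordering, so those that lie on $P$ form a subpath $Q$. If there are no such edges, choose $x_{\sigma c}$ arbitrarily. Otherwise, $Q$ has a vertex $u\in A_\sigma$, and we set $x_{\sigma c}=b_\sigma(u)$. Then $s_{\sigma c}(u)=a_{\sigma c}$. By \eqref{eq:signature}, the signatures $s_{\sigma c}$ along $Q$ alternate between $a_{\sigma c}$ and $a_{\sigma c}\oplus(\sigma c)$, which is the claim for $\sigma c$.
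\end{proof}

Fix a selection $x$. Call a non-leaf $\sigma$ an \emph{$A$-node} if $x_{\sigma0}=x_{\sigma1}$, and a \emph{$B$-node} otherwise. In the first case $A_{\sigma0}=A_{\sigma1}$, and in the second $B_{\sigma0}=B_{\sigma1}$. Call a leaf an \emph{$A$-leaf} if at least $r$ of its $2r$ proper prefixes are $A$-nodes, and define \emph{$B$-leaves} in the same way. Every leaf is of at least one of these two kinds. Let
\[
C(x)=\bigcup_{\tau\text{ an $A$-leaf}}A_\tau\;\cup\bigcup_{\tau\text{ a $B$-leaf}}B_\tau.
\]
The next lemma is a version of the classical estimate for the survival probability of a critical branching process.

\begin{lemma}[The cover is small]\label{lem:cover}
For every fixed selection $x$ and every $v\in V$, we have
\[
\Pr[v\in C(x)]\leq\frac4{r+2}.
\]
\end{lemma}
\begin{proof}
Replacing each $x_{\sigma c}$ by $x_{\sigma c}\oplus c$ exchanges the roles of $A$ and $B$. It thus suffices to show that $v$ lies in the first union with probability at most $2/(r+2)$.

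For a string $\sigma$, let $\mathcal E_\sigma$ be the event that some $A$-leaf $\tau$ beginning with $\sigma$ satisfies $b_{\tau|i}(v)=x_{\tau|(i+1)}$ for all $|\sigma|\leq i<2r$. Let $p_\sigma=\Pr[\mathcal E_\sigma]$. Define $j(\sigma)$ to be $r$ minus the number of $A$-nodes among the proper prefixes of $\sigma$, or $0$ if this is negative. We claim that
\[
p_\sigma\leq\frac2{j(\sigma)+2}.
\]
For the empty string, this is the bound we want.

We use downward induction on $|\sigma|$, and write $j=j(\sigma)$. The claim is trivial when $j=0$, so assume that $j\geq1$. If $\sigma$ is a leaf, then it is not an $A$-leaf and $p_\sigma=0$. Otherwise,
\[
\mathcal E_\sigma=\bigl(\{b_\sigma(v)=x_{\sigma0}\}\cap\mathcal E_{\sigma0}\bigr)\cup\bigl(\{b_\sigma(v)=x_{\sigma1}\}\cap\mathcal E_{\sigma1}\bigr).
\]
The event $\mathcal E_{\sigma c}$ depends only on the bits $b_\rho(v)$ for which $\rho$ begins with $\sigma c$. Hence $b_\sigma(v)$, $\mathcal E_{\sigma0}$ and $\mathcal E_{\sigma1}$ are mutually independent. If $\sigma$ is a $B$-node, then $j(\sigma0)=j(\sigma1)=j$ and $p_\sigma=(p_{\sigma0}+p_{\sigma1})/2\leq2/(j+2)$. If $\sigma$ is an $A$-node, then $j(\sigma0)=j(\sigma1)=j-1$ and
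\[
p_\sigma=\frac{1-(1-p_{\sigma0})(1-p_{\sigma1})}2\leq\frac12\left(1-\Bigl(\frac{j-1}{j+1}\Bigr)^2\right)=\frac{2j}{(j+1)^2}\leq\frac2{j+2}.\qedhere
\]
\end{proof}

The selection followed by a path depends on the random bits, so we finish with a union bound over all selections.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For a fixed selection $x$, the events $\{v\in C(x)\}$ with $v\in V$ are independent. By Lemma~\ref{lem:cover} and Hoeffding's inequality,
\[
\Pr\left[|C(x)|\geq\frac{4n}{r+2}+2^r\sqrt n\right]\leq\exp\left(-\frac{2(2^r\sqrt n)^2}n\right)=\exp\bigl(-2^{2r+1}\bigr).
\]
There are fewer than $2^{2r+1}$ nonempty strings, and so fewer than $2^{2^{2r+1}}$ selections. We can therefore fix an outcome of the bits for which
\[
|C(x)|\leq\frac{4n}{r+2}+2^r\sqrt n\leq\frac{4n}{r+2}+\frac n{\log^2n}
\]
holds for every selection $x$.

Let $P$ be a monotone path in the resulting ordering, and let $x$ be given by Lemma~\ref{lem:selection}. An edge of $P$ of type $\tau$ meets both $A_\tau$ and $B_\tau$, and at least one of these sets is contained in $C(x)$. Thus every edge of $P$ meets $C(x)$. Each vertex lies on at most two edges of $P$, so the length of $P$ is at most
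\[
2|C(x)|\leq\frac{8n}{r+2}+\frac{2n}{\log^2n}=(16+o(1))\frac n{\log n}.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
Our results can be restated in the language of Tur\'an problems for edge-ordered graphs \cite{GMNPTV}. By Theorem~\ref{thm:lower}, an $n$-vertex edge-ordered graph with no monotone path of length $k$ has $O(nk\log^3k)$ edges. Conversely, for large $k$ and $n\geq k\log k$, disjoint cliques of order $\Theta(k\log k)$, ordered as in Theorem~\ref{thm:upper}, give such a graph with $\Omega(nk\log k)$ edges.

The three logarithms in Theorem~\ref{thm:lower} have separate sources. One comes from sharing the water among $L+1$ tanks, one from the Cauchy--Schwarz step in Lemma~\ref{lem:remove}, and one from the fact that the edges provided by Lemma~\ref{lem:expand} may be only a $1/d$ fraction of those at $v$. The last loss would disappear if the exploration could always leave a vertex along a typical edge. We suspect that the upper bound is closer to the truth.

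\begin{question}
Is $f(K_n)=\Theta(n/\log n)$?
\end{question}

Our proof gives nothing more for complete graphs than for arbitrary graphs of the same average degree. This raises the possibility that complete graphs are the worst case, which Theorems~\ref{thm:lower} and~\ref{thm:upper} confirm up to a factor of $O(\log^2d)$.

\begin{question}
Is there a constant $c>0$ such that $f(G)\geq c\,f(K_{d+1})$ for every positive integer $d$ and every graph $G$ of average degree at least $d$?
\end{question}

\end{document}
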